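\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\dlink}{\mathrm{lk}{\downarrow}}
\newcommand{\newword}[1]{\textbf{#1}}
\DeclareMathOperator{\PIP}{PIP}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rank}{rank}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}

\begin{document}

\title[PIP Groups of Surfaces are of Type $F_\infty$]{The Piecewise Integral Projective Group\\ of a Surface is of Type $F_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

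\keywords{Thompson's groups, piecewise integral projective homeomorphism, finiteness properties, secondary polytope}
\subjclass[2020]{20F65, 20J05, 20E32, 52B20}

\begin{abstract}
We show that the group of piecewise integral projective homeomorphisms of a compact surface has type~$F_\infty$. These groups are the two-dimensional members of a family, going back to Thurston, whose one-dimensional members are Thompson's groups $F$ and~$T$. We deduce that there is a simple group of type $F_\infty$ which is dense among the orientation-preserving homeomorphisms of the $2$-sphere. The proof builds a Stein complex out of secondary polytopes, and then studies descending links in a complex of local moves, following a method of Belk and Matucci.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact triangulated $n$-manifold, and let $\PIP(M)$ be its group of piecewise integral projective homeomorphisms. These are the homeomorphisms given, in homogeneous barycentric coordinates, by a matrix in $\GL_{n+1}(\Z)$ on each of finitely many rational simplices. The notion is due to Thurston, who observed in the 1970s that the orientation-preserving groups of the interval and the circle are Thompson's groups $F$ and~$T$. Cannon, Floyd and Parry define the group of the $n$-simplex for all~$n$ in \cite[\S7]{CFP}.

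A group is of \newword{type $\boldsymbol{F_k}$} if it has a classifying space with finite $k$-skeleton, and of \newword{type $\boldsymbol{F_\infty}$} if this holds for all~$k$. Type $F_\infty$ is known for $F$ and $T$ \cite{Brown,BrownGeoghegan}, and for many other groups acting on one-manifolds \cite{Farley,Stein}. It is also known for Brin's higher-dimensional groups $nV$ \cite{Brin,Fluch}, for many of their twisted versions~\cite{BelkZaremsky}, and for R\"over's group~\cite{BelkMatucci}, but these act on Cantor sets. Much less is known about piecewise defined homeomorphisms of manifolds of dimension two or more (see \cite{CalegariRolfsen,Epstein} for the piecewise linear case). As far as we know, it has remained open whether $\PIP(M)$ is even finitely generated for any such manifold.

Our main result settles this problem in dimension two.

\begin{maintheorem}
For every compact connected surface $M$, with or without boundary, the group $\PIP(M)$ has type~$F_\infty$.
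\end{maintheorem}

In particular these groups are finitely presented. For the sphere, $\PIP(S^2)$ is the group of homeomorphisms of $\R^3$ that agree with an element of $\GL_3(\Z)$ on each cone of a finite rational fan. By Beynon's duality~\cite{Beynon}, it is also the automorphism group of the free abelian lattice-ordered group of rank three. Writing $\PIP^+(S^2)$ for the orientation-preserving subgroup, we obtain a two-dimensional counterpart of~$T$.

\begin{maincorollary}
The commutator subgroup of\/ $\PIP^+(S^2)$ is a simple group of type $F_\infty$, and is dense in the group of all orientation-preserving homeomorphisms of~$S^2$.
\end{maincorollary}

Simple groups of type $F_\infty$ are by now plentiful~\cite{OpenAI}, so the interest here lies in the action. We know of no earlier finitely presented simple group that is dense in this homeomorphism group.

The plan of the proof comes from Belk and Matucci's treatment of R\"over's group~\cite{BelkMatucci}, which builds on work of Brown~\cite{Brown} and Stein~\cite{Stein}. They pass from a directed poset to a Stein complex, and then regroup its simplices into products, so that the vertices of a descending link are single moves with small support. Any one move interferes with only a few members of a large family of disjoint moves, and a criterion of Belk and Forrest turns this into high connectivity. We apply this idea to triangulations of~$M$, where Euler's formula supplies the large family of disjoint moves.

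Two new difficulties arise. First, Stein's argument requires an understanding of the intervals in the poset, which we do not have. We instead obtain our Stein complex by collapsing a union of secondary polytopes, using Howe's theorem on lattice polytopes. In degree zero this recovers the weak factorization theorem for toric threefolds, due to Danilov~\cite{Danilov} and extended to all dimensions by Morelli~\cite{Morelli} and W{\l}odarczyk~\cite{Wlodarczyk}, and our induction on determinants is in the spirit of their work. Second, a large triangulation need not be a subdivision of any smaller one. We therefore map the Stein complex into a larger complex of local moves, which we never need to show is contractible.

Both Howe's theorem and our use of Euler's formula are special to surfaces, and the proof says nothing about $\PIP(M)$ in dimensions three and higher. We also do not decide whether $\PIP^+(S^2)$ is perfect.

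\bigskip
\section{Notation and Background}

This section defines the groups and the triangulations on which they act, and records the finiteness criterion that we will verify. Standard facts about rational fans can be found in~\cite{CLS}.

\subsection{Piecewise integral projective maps}
Let $K$ be a finite simplicial complex with vertex set~$V$.
\begin{itemize}
\item The \newword{cone} $CK\subset\R^V$ consists of $0$ and the nonnegative vectors whose support is a simplex of~$K$. We identify $|K|$ with the set of rays in~$CK$.\smallskip
\item A point of $|K|$ is \newword{rational} if its ray contains a nonzero vector of $\Z^V$. We identify such a point with the primitive lattice vector on its ray.\smallskip
\item A \newword{rational subdivision} of $K$ is a subdivision into convex polytopes with rational vertices, meeting face to face.\smallskip
\item A simplex with rational vertices $v_0,\ldots,v_d$, contained in a simplex of~$K$, is \newword{unimodular} if $v_0,\ldots,v_d$ are part of a basis of~$\Z^V$. We parametrize it by $[s_0:\cdots:s_d]\mapsto[s_0v_0+\cdots+s_dv_d]$.
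\end{itemize}
A subdivision $K'$ into unimodular simplices is called unimodular. In this case the parametrizations identify $CK'$ with $CK$, and match up their lattice points.

A homeomorphism $|K|\to|L|$ is \newword{piecewise integral projective}, or \newword{PIP}, if it takes the simplices of some unimodular subdivision of $K$ to those of some unimodular subdivision of~$L$, respecting parametrizations.

Suppose that $S$ and $S'$ are rational subdivisions of $K$ and that $S'$ refines~$S$. We call $S'$ \newword{regular} over $S$ if there is a continuous function $\phi\colon CK\to\R$ which is convex on the cone over each maximal cell of~$S$, and whose maximal domains of linearity there are the cones over maximal cells of~$S'$. Regularity is transitive: if $\phi$ and $\phi'$ serve for two successive refinements, then $N\phi+\phi'$ serves for the composite when $N$ is large. The following is toric resolution of singularities \cite[Theorem~11.1.9]{CLS}.

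\begin{proposition}\label{prop:Resolution}
Every rational subdivision $S$ has a unimodular refinement which is regular over $S$ and contains every unimodular simplex of~$S$.\hfill\qedsymbol
\end{proposition}

Applying this to the overlay of two subdivisions shows that PIP homeomorphisms can be composed.

Subdividing an edge $uv$ at the point $u+v$ is unimodular. Alexander~\cite{Alexander} proved that PL homeomorphic complexes are related by edge subdivisions and their inverses, which gives the next statement.

\begin{proposition}\label{prop:Alexander}
Homeomorphic compact triangulated manifolds of dimension at most two are PIP homeomorphic.\hfill\qedsymbol
\end{proposition}

\subsection{Triangulations}
From now on $M=|K|$ is a compact connected surface, and $\Delta$ is the standard $2$-simplex. A \newword{parametrized triangle} in $M$ is a PIP homeomorphism from $\Delta$ onto a subcomplex of a unimodular subdivision of~$K$. A \newword{triangle} is a parametrized triangle up to permutation of the three coordinates. Thus different triangles may have the same image. There are countably many triangles.

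\begin{definition}
A \newword{triangulation} of $M$ is a finite set $T$ of triangles whose vertices, edges and interiors form a cell decomposition of~$M$, such that two triangles sharing an edge give it the same parametrization. The \newword{rank} of $T$ is its number of triangles. A triangulation $F$ \newword{subdivides} $T$ if, in the coordinates of each triangle of~$T$, it is a unimodular subdivision of $\Delta$ with the standard parametrizations.
\end{definition}

We allow several edges to have the same endpoints, but there are no loops, since triangles are embedded. If $T$ is a simplicial complex then $|T|\to M$ is a PIP homeomorphism, so we may use $T$ in place of~$K$. By Proposition~\ref{prop:Resolution}, finitely many triangulations always have a common simplicial subdivision.

\begin{proposition}\label{prop:Finite}
The group $\PIP(M)$ acts on the triangulations of each rank with finite stabilizers and finitely many orbits. Each triangulation subdivides only finitely many others.
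\end{proposition}
\begin{proof}
The elements taking $T$ to $T'$ correspond bijectively to the combinatorial isomorphisms $T\to T'$, which proves the first sentence.

For the second, it is enough to show that $\Delta$ has only finitely many unimodular subdivisions with $N$ triangles. Normalize the area of $\Delta$ to be~$1$. A unimodular triangle whose vertices have coordinate sums $d_0,d_1,d_2$ then has area $1/(d_0d_1d_2)$. There are only finitely many ways to write $1$ as a sum of $N$ unit fractions, so the coordinate sums are bounded in terms of~$N$.
\end{proof}

\subsection{A finiteness criterion}
We will use the following standard domination argument in place of Brown's criterion.

\begin{proposition}\label{prop:Criterion}
Let $E$ be a contractible free $G$-CW complex and let $k\geq2$. Suppose there is a $G$-equivariant map $E^{(k)}\to Y$, where $Y$ is a simplicial $G$-complex with finite stabilizers and finitely many orbits of simplices. Then $G$ has type~$F_k$.
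\end{proposition}
\begin{proof}
Let $B=E/G$ and $W=(Y\times E)/G$. Since finite groups have type $F_\infty$, the space $W$ is homotopy equivalent to a complex with finite skeleta \cite[\S6.1 and \S7.3]{Geoghegan}. By hypothesis the inclusion $B^{(k)}\to B$ factors through~$W$. Hence $G$ is a retract of a finitely presented group, and is finitely presented.

Moreover, for $i\leq k$ the natural map $H^i(G;A)\to H^i(W;A)$ is injective for every $G$-module~$A$. So $\varinjlim H^i(G;A_j)=0$ for $i\leq k$ whenever $\varinjlim A_j=0$. By the Bieri--Eckmann criterion \cite[Theorem~1.3]{Bieri}, the group $G$ has type $FP_k$, and therefore type~$F_k$.
\end{proof}

\bigskip
\section{The Poset of Subdivisions}

Here we introduce a directed poset $\P$ of triangulations, and attach a contractible complex of polytopes to each of its elements.

Let $\P$ be the set of simplicial triangulations of~$M$. Write $T\leq T'$ if $T'$ subdivides $T$ and is regular over~$T$. This partial order is invariant under $\PIP(M)$.

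\begin{proposition}\label{prop:Directed}
Any two elements of $\P$ have an upper bound.
\end{proposition}
\begin{proof}
Let $T_0$ be a common subdivision of $T_1,T_2\in\P$. For each triangle $t$ of $T_1$ and each edge $e$ of $T_0$ in~$t$, choose an integral linear form $\lambda$ on the ambient space of $CT_1$ that vanishes on $e$ but not on~$t$. The sum of the functions $|\lambda|$ is convex. Its domains of linearity form a rational subdivision $S_1$ which refines $T_0$ and is regular over~$T_1$. Construct $S_2$ from $T_2$ in the same way.

Let $S$ be the overlay of $S_1$ and $S_2$ in $T_0$. The function defining $S_2$ is convex on the cone over each polygon of~$S_1$, so $S$ is regular over~$S_1$. Likewise $S$ is regular over~$S_2$. Proposition~\ref{prop:Resolution} applied to $S$ now gives an upper bound.
\end{proof}

\begin{definition}
Let $T\in\P$. A \newword{marked subdivision} $S$ of $T$ is a rational subdivision that is regular over~$T$, together with a finite set $A(S)$ of rational points, called \newword{marks}, which includes every corner of every polygon. We say that $S'$ is a \newword{face} of $S$ if its polygons refine those of $S$ and $A(S')\subseteq A(S)$.
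\end{definition}

Let $R(S)\subseteq\R^{A(S)}$ be the span of the linear relations among marks that lie in a common polygon of~$S$.

\begin{proposition}\label{prop:Secondary}
The marked subdivisions of $T$ are the cells of a contractible regular CW complex $\Sigma(T)$. The closed cell $S$ is a convex polytope of dimension $\dim R(S)$.
\end{proposition}
\begin{proof}
Let $A$ be a finite set of rational points containing the vertices of~$T$. A vector $\psi\in\R^A$ determines a marked subdivision of each triangle $t$ of~$T$: take the largest homogeneous convex function on the cone over $t$ that is at most $\psi$ on $A\cap t$, and mark the points where equality holds. By a theorem of Gelfand, Kapranov and Zelevinsky \cite[Chapter~7, Theorem~2.4]{GKZ}, the resulting partition of $\R^A$ is the normal fan of a polytope, the secondary polytope of $A\cap t$. Inclusion of its faces corresponds to the relation defined above.

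The convex functions on adjacent triangles agree along their common edge, so $\psi$ determines a marked subdivision of~$T$. Every $S$ with $A(S)\subseteq A$ arises in this way. Hence these $S$ form the face poset of the Minkowski sum, over all~$t$, of the secondary polytopes. Its top face is $T$ with the set of marks~$A$. The complex $\Sigma(T)$ is the directed union of these polytopes as $A$ grows, so it is contractible.

Finally, take $A=A(S)$. The vectors $\psi$ that determine $S$ form a nonempty open subset of the annihilator of $R(S)$, which gives the dimension.
\end{proof}

If the rational point $w$ is not a corner of~$S$, let $S+w$ and $S-w$ be the marked subdivisions with the same polygons as $S$ and with marks $A(S)\cup\{w\}$ and $A(S)\setminus\{w\}$. A function on $A(S-w)$ that is linear on each polygon extends uniquely to such a function on $A(S+w)$. Hence $S-w$ is a face of $S+w$ of codimension one. The next lemma cancels such pairs of cells.

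\begin{lemma}\label{lemma:Collapse}
Let $Y$ be a subcomplex of $\Sigma(T)$, and let $\kappa$ be an order-preserving function from the cells of $Y$ to a well-ordered set with least element~$0$. Suppose that for each value $j\neq0$ there is a rational point $w_j$ with the following property: if $\kappa(S)=j$, then $w_j$ is not a corner of~$S$, both cells $S\pm w_j$ lie in~$Y$, and $\kappa(S\pm w_j)=j$. Then the inclusion of $\kappa^{-1}(0)$ in $Y$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
By transfinite induction, it suffices to show that the inclusion of $\{\kappa<j\}$ in $\{\kappa\leq j\}$ is a homotopy equivalence for each $j\neq 0$. Write $w=w_j$. The cells with $\kappa=j$ fall into pairs $\{S,S+w\}$ with $w\notin A(S)$. If $S'$ is a face of $S+w$ with $\kappa(S')=j$, then $S'-w$ is a face of~$S$. So $S'$ belongs either to the same pair or to a pair of smaller dimension.

Attach the pairs in order of dimension. Each polytope $S+w$ is then attached along the complement in its boundary of the open facet~$S$, and it deformation retracts onto this complement.
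\end{proof}

\bigskip
\section{The Stein Complex}

The polygons occurring in $\Sigma(T)$ fall into infinitely many classes under $\GL_3(\Z)$. In this section we apply Lemma~\ref{lemma:Collapse} twice to reach a contractible subcomplex in which only finitely many occur. Each polygon lies in a triangle of~$T$, so we regard its marks as vectors in~$\Z^3$.

The \newword{hull} of a polygon of $S$ is the convex hull in $\R^3$ of its marks and the origin. A lattice polytope is \newword{terminal} if it contains no lattice points other than its vertices. Any lattice polytope inside a terminal one is terminal. Hence the cells all of whose hulls are terminal form a subcomplex $\Sigma'(T)$ of $\Sigma(T)$.

\begin{lemma}\label{lemma:Terminal}
The complex $\Sigma'(T)$ is contractible.
\end{lemma}
\begin{proof}
Well-order the non-terminal hulls occurring in $\Sigma(T)$ so that those of smaller volume come first. Let $\kappa(S)$ be the greatest non-terminal hull of~$S$, or $0$ if there is none. Each hull of a face of $S$ lies in a hull of~$S$, so $\kappa$ is order-preserving.

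A non-terminal hull $P$ contains a lattice point $w_P$ that is not a vertex, and after dividing by an integer we may take $w_P$ to be primitive. Suppose $\kappa(S)=P$, and let $C$ be the polygon with hull~$P$. The corners of $C$ are vertices of~$P$, so $w_P$ is not a corner of~$S$. Adding or removing the mark $w_P$ does not change~$P$. If $w_P$ lies on a side shared with another polygon, then it is a non-vertex point of the face common to the two hulls, so the other hull does not change either. Lemma~\ref{lemma:Collapse} and Proposition~\ref{prop:Secondary} now give the result.
\end{proof}

A terminal tetrahedron can have arbitrarily large volume. To go further we need the following theorem, whose proof appears in~\cite{Scarf}. The case of tetrahedra is due to White~\cite{White}.

\begin{theorem}[Howe]\label{thm:Howe}
For every terminal lattice polytope in $\R^3$, there is a surjective affine function $\Z^3\to\Z$ taking only the values $0$ and $1$ on its vertices.\hfill\qedsymbol
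\end{theorem}

By the \newword{index} of three vectors in $\Z^3$ we mean the absolute value of their determinant. The point $w$ in the next lemma is the one used to blow up a terminal quotient singularity (see \cite{Danilov,Kawamata}).

\begin{lemma}\label{lemma:Point}
Let $A$ be the set of marks of a polygon with terminal hull. Suppose that $\tau=\{v_1,v_2,v_3\}\subseteq A$ has index $d\geq2$, and that no triple in $A$ has greater index. Then there is a unique lattice point
\[
w\;=\;s_1v_1+s_2v_2+s_3v_3\qquad\text{with }0<s_i<1\text{ and }s_1+s_2+s_3=1+1/d.
\]
This point is primitive, the convex hull of $A\cup\{0,w\}$ is terminal, and every triple in $A\cup\{w\}$ that contains $w$ has index less than~$d$.
\end{lemma}
\begin{proof}
The vertices of the hull are $0$ and the points of~$A$. By Theorem~\ref{thm:Howe}, we can choose a basis of $\Z^3$ in which each of them has last coordinate $0$ or~$1$. Call this coordinate the level.

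A planar lattice triangle with no lattice points other than its vertices has area~$1/2$. So any two marks at level $0$ form a basis of $\Z^2\times\{0\}$, and any three marks at level $1$ have index~$1$. It follows that $\tau$ consists of two points $c,c'$ at level $1$ and one point $a$ at level~$0$. The vectors $c'-c$ and $a$ are primitive, so we can arrange that
\[
c=(0,0,1),\qquad c'=(1,0,1),\qquad a=(p,d,0),\qquad 0<p<d.
\]
Any $w$ as in the statement has level $1$, so its coefficient of $a$ is $1/d$. This forces $w=(1,1,1)$, and this point does have the required form.

Let $u=(x,y,1)$ be another mark at level~$1$. Then $y=\pm1$, and the indices of $\{c,u,a\}$ and $\{c',u,a\}$ give
\[
|xd-yp|\leq d\qquad\text{and}\qquad|(x-1)d-yp|\leq d.
\]
Hence $u=w$ or $u=w'$, where $w'=(0,-1,1)$. The points $c,w,c',w'$ are the vertices of a parallelogram of area~$1$. Every lattice point of the convex hull of $A\cup\{0,w\}$ lies in its face at level $0$ or its face at level~$1$, so this polytope is terminal.

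A triple containing $w$ has index at most $1$, unless its other members are one of $c,c',w'$ and a mark $b=(x,y,0)$. For such a mark we have $|y|\leq d$, from the index of $\{c,c',b\}$, and $|dx-py|\leq1$, since $a$ and $b$ are equal or form a basis. The three possible indices are therefore
\[
|y-x|\leq d-p+\frac1d,\qquad |x|\leq p+\frac1d,\qquad |y-2x|\leq|d-2p|+\frac2d,
\]
and each is less than~$d$.
\end{proof}

\begin{definition}
A marked subdivision is \newword{elementary} if its hulls are terminal and any three marks in a common polygon have index $0$ or~$1$. Let $Z(T)$ be the subcomplex of $\Sigma(T)$ formed by the elementary cells.
\end{definition}

The vertices of $Z(T)$ are exactly the triangulations $T'\geq T$.

\begin{proposition}\label{prop:Contractible}
For each $T\in\P$, the complex $Z(T)$ is contractible.
\end{proposition}
\begin{proof}
Consider the triples of rational points that lie in a triangle of $T$ and have index at least~$2$. Well-order them so that those of smaller index come first. For a cell $S$ of $\Sigma'(T)$, let $\kappa(S)$ be the greatest such triple among the marks of a single polygon, or $0$ if there is none. This function is order-preserving, and $\kappa^{-1}(0)=Z(T)$.

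Suppose that $\kappa(S)=\tau$. The point $w$ of Lemma~\ref{lemma:Point} depends only on~$\tau$. It lies in the interior of the polygon containing~$\tau$, so it is not a corner and lies in no other polygon. By that lemma, both $S\pm w$ lie in $\Sigma'(T)$ and have $\kappa=\tau$. Now apply Lemmas~\ref{lemma:Collapse} and~\ref{lemma:Terminal}.
\end{proof}

We regard a cell $S$ of $Z(T)$ as a set of marked polygons in~$M$, each with its integral projective structure. By transitivity of regularity, a refinement of $S$ is regular over $T$ exactly when it is regular over~$S$, so the faces of $S$ do not depend on~$T$. For the same reason, $Z(T')$ is a subcomplex of $Z(T)$ whenever $T\leq T'$. We define the \newword{Stein complex} to be
\[
Z\;=\;\bigcup_{T\in\P}Z(T).
\]
The group $\PIP(M)$ permutes its cells, and acts simplicially on its barycentric subdivision.

\begin{proposition}\label{prop:MapToStein}
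Let $G\leq\PIP(M)$, let $E$ be a free $G$-CW complex, and let $N\in\N$. Then there is a $G$-equivariant cellular map $E\to Z$ whose image lies in the union of the $Z(T)$ with $\rank(T)>N$.
\end{proposition}
\begin{proof}
Any $E$ maps equivariantly and cellularly to a contractible simplicial complex on whose simplices $G$ acts freely, so we may assume that $E$ is such a complex. Using Proposition~\ref{prop:Directed} and induction on dimension, choose $T_\sigma\in\P$ of rank greater than $N$ for each simplex~$\sigma$, equivariantly, so that $T_\rho\leq T_\sigma$ whenever $\rho\subseteq\sigma$.

To the simplex $\sigma_0\subset\cdots\subset\sigma_p$ of the barycentric subdivision, assign the complex $Z(T_{\sigma_0})$. This assignment is equivariant and preserves inclusions, and its values are contractible by Proposition~\ref{prop:Contractible}. So we can construct, one orbit of simplices at a time, an equivariant cellular map sending each simplex into its assigned complex.
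\end{proof}

Call a polygon of an elementary cell \newword{active} if it has more than three marks. An inactive polygon of $S$ is a unimodular triangle, and it is also an inactive polygon of every face of~$S$.

\begin{lemma}\label{lemma:Active}
A cell of $Z$ of dimension at most $k$ has at most $(4k)^3$ active polygons.
\end{lemma}
\begin{proof}
The space $R(S)$ has dimension at most $k$ and is spanned by relations involving at most four marks. So all of its elements are supported on one set of at most $4k$ marks. An active polygon carries a nontrivial relation, and hence contains three points of this set. Three given points lie in at most two polygons, and $2\binom{4k}{3}\leq(4k)^3$.
\end{proof}

\bigskip
\section{A Complex of Local Moves}

We next define complexes $X_r$ whose simplices record bounded changes made independently in disjoint parts of~$M$. From here on, triangulations are not assumed to be simplicial.

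\begin{definition}
An \newword{$\boldsymbol{r}$-frame} is a triangulation $F$ together with a partition of its triangles into \newword{blocks} of size at most~$r$. A \newword{wall} is an edge of $F$ lying between triangles from different blocks. A triangulation $T$ \newword{fits} the frame if $F$ subdivides $T$ and every wall is an edge of~$T$.

Let $X_r$ be the simplicial complex whose vertices are the triangulations of~$M$, and whose simplices are the sets of triangulations that fit a common $r$-frame.
\end{definition}

If $T$ fits an $r$-frame, then each triangle of $T$ lies in a single block, and each block contains between $1$ and $r$ triangles of~$T$.

\begin{note}
The triangulations fitting a frame form a product, with one factor for each block. These products play the role of the polysimplices in~\cite{BelkMatucci}. We do not need them to meet along common faces, since Lemma~\ref{lemma:Moves} below simplifies the descending links directly.
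\end{note}

Let $X_r^{\leq n}$ be the full subcomplex spanned by the triangulations of rank at most~$n$.

\begin{proposition}\label{prop:Cocompact}
The group $\PIP(M)$ acts on $X_r^{\leq n}$ with finite stabilizers and finitely many orbits of simplices.
\end{proposition}
\begin{proof}
The vertices of a simplex of $X_r^{\leq n}$ have a common subdivision of rank at most~$rn$. So this follows from Proposition~\ref{prop:Finite}.
\end{proof}

\begin{proposition}\label{prop:SteinToLocal}
For each $k$ and all sufficiently large~$r$, there is a $\PIP(M)$-equivariant map $Z^{(k)}\to X_r$.
\end{proposition}
\begin{proof}
Let $C$ be an active polygon of an elementary cell. Some three of its marks form a basis of~$\Z^3$, and in this basis all of its marks have coordinates in $\{0,\pm1\}$. So there are finitely many possibilities for $C$ and its marks, up to $\GL_3(\Z)$.

Overlay all subdivisions of $C$ into straight triangles whose corners are marks. The vertices of the overlay on $\partial C$ are exactly the marks on~$\partial C$, and the edges between consecutive ones are unimodular. By Proposition~\ref{prop:Resolution}, the overlay has a unimodular refinement $F_C$ with no further vertices on~$\partial C$. We can choose $F_C$ to have at most $b$ triangles, where $b$ is an absolute constant.

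Now let $S$ be a cell of dimension at most~$k$. The $F_C$ and the inactive polygons of $S$ together form a triangulation. Put all triangles of all the $F_C$ in one block, and make each inactive polygon a block by itself. By Lemma~\ref{lemma:Active} this is an $r$-frame for all $r>b(4k)^3$, and every vertex of the cell $S$ fits it. Send the barycenter of $S$ to the barycenter of the simplex of $X_r$ spanned by these vertices, and extend linearly over the barycentric subdivision.
\end{proof}

The advantage of $X_r$ over $Z$ is that it offers many ways to lower the rank. Let $B$ be a set of triangles of~$T$. An \newword{$\boldsymbol{r}$-reduction of $\boldsymbol{T}$ in $\boldsymbol{B}$} is a triangulation $T'$ of smaller rank such that $T$ and $T'$ fit an $r$-frame in which one block subdivides $B$ and every other block is a single triangle of~$T$.

To construct reductions, consider abstract triangulated discs with a given polygon as boundary. Call two of them \newword{equivalent} if they have unimodular subdivisions that leave the boundary edges undivided and are isomorphic relative to the boundary. This relation is transitive, by Proposition~\ref{prop:Resolution} applied to an overlay. A \newword{wheel} is the cone on a polygon with at least three sides. A \newword{flip} replaces one diagonal of a quadrilateral by the other.

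\begin{lemma}\label{lemma:Wheel}
Discs that differ by a flip are equivalent. All triangulations of a polygon without interior vertices are equivalent to each other and to the wheel.
\end{lemma}
\begin{proof}
Subdividing either diagonal of a quadrilateral gives a wheel with four spokes, which proves the first statement. Any two triangulations of a polygon without interior vertices are related by flips. In a wheel, we can flip spokes until only three remain. The three triangles at the center then form the unimodular subdivision of a triangle $abc$ at $a+b+c$, so the center can be removed.
\end{proof}

\begin{lemma}\label{lemma:Colors}
Color the vertices of a polygon using at least three colors, so that adjacent vertices have different colors. Then it can be triangulated by diagonals whose ends have different colors.
\end{lemma}
\begin{proof}
If some color occurs only once, use all the diagonals at that vertex. Otherwise choose three consecutive vertices with distinct colors, cut off the middle one, and use induction.
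\end{proof}

\begin{proposition}\label{prop:Reductions}
There is a constant $r_0$ with the following property. For each~$N$, every triangulation $T$ of sufficiently large rank has $r_0$-reductions in $N$ pairwise disjoint sets of triangles.
\end{proposition}
\begin{proof}
Let $n=\rank(T)\geq12$, and define the degree of a vertex to be the number of triangles containing it. There are at least $3n/2$ edges, and hence at least $n/2+\chi(M)$ vertices. The degrees sum to~$3n$, so at least $n/4+\chi(M)$ vertices have degree at most~$11$. Discard those lying on a boundary circle with only two edges. The number discarded is bounded in terms of~$M$.

Let $v$ be one of the remaining vertices. Since $M$ is connected, some triangle $t$ not containing $v$ shares an edge $e$ with a triangle containing~$v$. Let $B_v$ consist of $t$ and the triangles containing~$v$. Gluing these along $e$ and the edges at $v$ gives an abstract disc~$D$. The natural map $D\to M$ is injective, except that it may identify some boundary vertices other than~$v$, and some boundary edges not containing~$v$.

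Form a polygon from the vertices of $\partial D$ other than~$v$, and color them by their images in~$M$. Adjacent vertices have different colors. This includes the two neighbors of $v$ when $v\in\partial M$, because that boundary circle has at least three edges. The vertices of $t$ provide three different colors. Let $D'$ be a triangulation of this polygon as in Lemma~\ref{lemma:Colors}. There are two cases.
\begin{itemize}
\item If $v\notin\partial M$, then flipping $e$ turns $D$ into a wheel. So $D$ is equivalent to $D'$ by Lemma~\ref{lemma:Wheel}, and $D'$ has two fewer triangles.\smallskip
\item If $v\in\partial M$, subdivide the edge of $D'$ joining the two neighbors of~$v$. The result has the same boundary as~$D$, and neither has interior vertices, so they are equivalent. Here $D'$ has one triangle fewer than~$D$.
\end{itemize}
In both cases we get a PIP homeomorphism $D'\to D$, and a common subdivision that leaves the edges of $\partial D$ undivided. Only finitely many abstract pairs $(D,D')$ occur, so we can take this subdivision to have at most $r_0$ triangles, where $r_0$ is an absolute constant. The vertices of each triangle of $D'$ have distinct images, so that triangle embeds in~$M$. Replacing $B_v$ by these triangles gives an $r_0$-reduction in~$B_v$.

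Finally, each $B_v$ has at most $12$ triangles, and each triangle belongs to at most $6$ of the sets~$B_v$. So when $n$ is large we can choose $N$ of them that are pairwise disjoint.
\end{proof}

\bigskip
\section{Descending Links}

It remains to push $X_r$ into one of its sublevel complexes. The tool for this is the criterion of Belk and Forrest for grounded flag complexes, as used in \cite[\S6]{BelkMatucci} (see also~\cite{BelkForrest}). Our links need not be flag complexes, so we use the following variant.

\begin{lemma}\label{lemma:Ground}
Let $L$ be a simplicial complex, and let $\Gamma$ be a simplex of $L$ with more than $2^{k+1}q$ vertices. Suppose that for each simplex $\sigma$ of dimension at most $k$ there is a set $\Gamma(\sigma)$, consisting of all but at most $q$ vertices of\/~$\Gamma$, such that $\sigma\cup\Gamma(\sigma)$ is a simplex. Then $L$ is $k$-connected.
\end{lemma}
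\begin{proof}
Let $\Gamma_\sigma$ be the intersection of the sets $\Gamma(\rho)$ over all faces $\rho$ of~$\sigma$. It is nonempty. Let $L_\sigma$ be the union of the simplices $\rho\cup\Gamma_\rho$ over the same faces. All of these contain~$\Gamma_\sigma$, so $L_\sigma$ is contractible, and $L_\rho\subseteq L_\sigma$ whenever $\rho\subseteq\sigma$.

Define $f\colon L^{(k)}\to\Gamma$ by sending the barycenter of $\sigma$ to a vertex of $\Gamma_\sigma$ and extending linearly. Both $f$ and the inclusion $L^{(k)}\to L$ map each $\sigma$ into~$L_\sigma$, so they are homotopic. Thus the inclusion is null-homotopic.
\end{proof}

Adjacent vertices of $X_r$ can have equal rank, so we must break ties. Choose an injection $\iota$ from the set of all triangles to~$\N$, and define
\[
h(T)\;=\;\sum_{t\in T}\bigl(1,2^{\iota(t)}\bigr)\;\in\;\Z^2,
\]
where $\Z^2$ is ordered lexicographically. Then $h$ is injective, and it well-orders the triangulations compatibly with rank. The \newword{descending link} $\dlink(T)$ is the full subcomplex of the link of $T$ in $X_r$ spanned by the $T'$ with $h(T')<h(T)$.

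Given triangulations $T\neq T'$, let $U(T,T')$ be the open set obtained from $M$ by deleting the vertices, edges and triangles that they have in common, with the same parametrization. We call $T'$ a \newword{move} at $T$ if $U(T,T')$ is connected. If $T$ and $T'$ fit a frame then $U(T,T')$ misses the walls, so each of its components lies in a single block.

\begin{lemma}\label{lemma:Moves}
The complex $\dlink(T)$ deformation retracts onto the full subcomplex $L(T)$ spanned by its moves.
\end{lemma}
\begin{proof}
Let $T'$ be a vertex of $\dlink(T)$, and let $U_1,\ldots,U_m$ be the components of $U(T,T')$. Each $U_i$ is a union of open cells of~$T$, and also of~$T'$, and its frontier consists of common cells. Using the cells of $T'$ in $U_i$ and those of $T$ elsewhere therefore gives a move~$T_i'$. It fits every frame that both $T$ and $T'$ fit. Since
\[
h(T')-h(T)\;=\;\sum_{i=1}^m\bigl(h(T_i')-h(T)\bigr),
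\]
some $T_i'$ has $h(T'_i)<h(T)$. Choose one and call it $\pi(T')$.

The function $\pi$ fixes the vertices of $L(T)$. For each simplex $\sigma$ of $\dlink(T)$, the set $\sigma\cup\pi(\sigma)$ is again a simplex. So $\pi$ is a simplicial retraction, and is homotopic to the identity along straight lines.
\end{proof}

\begin{proposition}\label{prop:Links}
Let $r\geq r_0$ and $k\in\N$. If the rank of $T$ is large enough, then its descending link in $X_r$ is $k$-connected.
\end{proposition}
\begin{proof}
We first note that frames can be combined. Suppose we select blocks from several $r$-frames that $T$ fits, so that no triangle of $T$ lies in two selected blocks. Each edge of $T$ separating a selected block from the rest of $M$ is a wall, and so is not subdivided. Hence the selected blocks, together with the remaining triangles of $T$ as blocks of size one, form an $r$-frame. If $T'$ fits one of the original frames and $U(T,T')$ lies in a block selected from that frame, then $T'$ fits the new one.

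Let $q=(k+1)r$ and $N>2^{k+1}q$. By Proposition~\ref{prop:Reductions}, if $\rank(T)$ is large then $T$ has $r$-reductions $T_1,\ldots,T_N$ in disjoint sets $B_1,\ldots,B_N$. Combining their frames shows that $\Gamma=\{\pi(T_1),\ldots,\pi(T_N)\}$ is a simplex of $L(T)$ with $N$ vertices.

Let $\sigma$ be a simplex of $L(T)$ of dimension at most~$k$, and choose an $r$-frame for $\sigma\cup\{T\}$. For each vertex $T'$ of~$\sigma$, select the block containing $U(T,T')$. These blocks contain at most $q$ triangles of $T$ in all, so they share a triangle with at most $q$ of the sets~$B_i$. Let $\Gamma(\sigma)$ consist of the $\pi(T_i)$ for all other~$i$. Combining frames again shows that $\sigma\cup\Gamma(\sigma)$ is a simplex of~$L(T)$. The result follows from Lemmas~\ref{lemma:Ground} and~\ref{lemma:Moves}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $G=\PIP(M)$, let $E$ be a contractible free $G$-CW complex, and let $k\geq2$. Propositions~\ref{prop:MapToStein} and~\ref{prop:SteinToLocal} give an equivariant map $E^{(k)}\to X_r$ for some $r\geq r_0$.

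The complex $X_r$ is built from $X_r^{\leq n}$ by adding the remaining vertices in the order given by~$h$, each time coning off a descending link. By Proposition~\ref{prop:Links}, the pair $(X_r,X_r^{\leq n})$ is $k$-connected when $n$ is large. This pair is $G$-invariant, even though $h$ is not. Since $G$ acts freely on~$E$, we can homotope our map equivariantly into $X_r^{\leq n}$, one orbit of cells at a time. By Propositions~\ref{prop:Cocompact} and~\ref{prop:Criterion}, the group $G$ has type~$F_k$.
\end{proof}

\bigskip
\section{A Simple Group}

We finish by proving the Corollary. Let $G=\PIP^+(S^2)$ and $G'=[G,G]$. The group $G$ has index two in $\PIP(S^2)$, so it has type~$F_\infty$. By a \newword{disc} we now mean the image of a triangle in~$S^2$. By Proposition~\ref{prop:Alexander}, any rational polyhedron homeomorphic to $\Delta$ is a disc. In particular, the closure of the complement of a disc is a disc. Let $G_D$ be the subgroup of elements that are the identity outside the disc~$D$.

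\begin{lemma}\label{lemma:Discs}
\quad
\begin{enumerate}
\item Every PIP homeomorphism between the boundaries of two discs extends to a PIP homeomorphism of the discs.
\item For any orientation-preserving parametrized triangles $t$ and $t'$, there is a $g\in G$ with $gt=t'$. If both lie in the interior of a disc~$D$, we can take $g\in G_D$.
\item The groups $G_D$ generate~$G$, and $G=G'G_D$ for every disc~$D$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), identify both discs with wheels using Proposition~\ref{prop:Alexander}, and extend by coning.

For the first part of (2), extend $t't^{-1}$ over the complementary disc. For the second, cut the annulus between $\partial D$ and $t(\partial\Delta)$ into two discs by a pair of rational polygonal arcs. Do the same for~$t'$, using arcs with the corresponding endpoints. Choose PIP homeomorphisms between the corresponding arcs, and apply~(1).

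For (3), let $g\in G$, and choose $t$ so small that $t$ and $gt$ lie in the interior of one disc~$D$. By (2), some $f\in G_D$ has $ft=gt$, and then $f^{-1}g$ is supported in the disc complementary to~$t$. So the $G_D$ generate~$G$. They are all conjugate, so each surjects onto~$G/G'$.
\end{proof}

The proof of simplicity is the commutator argument of Higman and Epstein (see~\cite{Epstein}).

\begin{proposition}
The group $G'$ is simple, and is dense in the group of orientation-preserving homeomorphisms of~$S^2$.
\end{proposition}
\begin{proof}
Let $N_0$ be the normal subgroup of $G$ generated by all the $[G_D,G_D]$. If $D_1$ and $D_2$ lie in the interior of~$D$, then $G_{D_1}$ and $G_{D_2}$ are conjugate in~$G_D$, so they have the same image in $G/N_0$. This applies to a disc and any disc inside it, and to any two small discs. So all the $G_D$ have the same abelian image in $G/N_0$, and therefore $N_0=G'$.

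Let $N$ be a nontrivial normal subgroup of~$G'$. Choose $f\in N$ and a disc $D$ disjoint from~$f(D)$. For $a,b\in G_D\cap G'$ we have $[a,b]=[[a,f],b]\in N$. Now let $D_0,D_1,D_2$ be disjoint discs in~$D$, and let $a,b\in G_{D_0}$. By Lemma~\ref{lemma:Discs}(3) there are $a'\in G_{D_1}$ and $b'\in G_{D_2}$ with $aa',bb'\in G'$, and so $[a,b]=[aa',bb']\in N$. Since $G=G'G_{D_0}$, the group $G'$ is transitive on discs. Hence $N$ contains $N_0=G'$.

For density, recall that an orientation-preserving homeomorphism of $S^2$ can be approximated by a PL homeomorphism~$f$ \cite{Moise}. We may assume that $f$ is a simplicial isomorphism between two subdivisions of $K$ of small mesh. After moving their vertices slightly, we may assume that both are rational. Choose PIP homeomorphisms between corresponding edges, and extend over the $2$-cells by Lemma~\ref{lemma:Discs}(1). This gives an element of $G$ close to~$f$. Multiplying by a suitable element supported in a very small disc moves it into~$G'$.
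\end{proof}

The group $G/G'$ is finitely generated. Since we have not shown that it is finite, one more argument is needed. The idea is that any drift in $G/G'$ can be cancelled inside the inactive triangles of the Stein complex.

\begin{proposition}
The group $G'$ has type~$F_\infty$.
\end{proposition}
\begin{proof}
Let $\alpha\colon G\to\Z^m$ be the quotient map onto $G/G'$ modulo torsion, and let $H$ be its kernel. As $G'$ has finite index in~$H$, it suffices to show that $H$ has type $F_k$ for every $k\geq2$. Throughout the proof, $t$ ranges over orientation-preserving parametrized triangles.

Choose a disc in the interior of $\Delta$ that is disjoint from its images under the two nontrivial rotations of~$\Delta$. Inside its image under some~$t_0$, choose $m$ disjoint discs. By Lemma~\ref{lemma:Discs}(3), these support elements mapping to the standard basis of~$\Z^m$. These elements commute, so they define a homomorphism $z_{t_0}\colon\Z^m\to G$ that splits~$\alpha$. Put $z_{gt_0}=gz_{t_0}g^{-1}$. By Lemma~\ref{lemma:Discs}(2) this defines a splitting $z_t$ for every~$t$, and it is well defined because an element fixing $t_0$ commutes with everything supported in~$t_0$. If $t$ and $t'$ come from the same triangulation, then the images of $z_t$ and $z_{t'}$ commute.

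Let $E$ be a contractible free $G$-CW complex with cocompact skeleta. By Proposition~\ref{prop:MapToStein} and Lemma~\ref{lemma:Active}, there is an equivariant map from $E^{(k)}$ to the subcomplex of $Z$ whose cells have at least one inactive polygon. To the barycenter of such a cell, assign the uniform probability measure on the $t$ that parametrize its inactive polygons. Extend linearly over the barycentric subdivision and pull back. This gives finitely supported probability measures $\mu_x$ depending continuously and equivariantly on $x\in E^{(k)}$. Inactive polygons persist in faces, so the support of each $\mu_x$ comes from a single triangulation.

Choose a finite subcomplex $Q$ whose translates cover $E^{(k)}$, and an equivariant function $\gamma\colon E^{(k)}\to G$ with $x\in\gamma(x)Q$. There is a finite set $\mathcal{T}$ such that $\mu_x$ is supported in $\gamma(x)\mathcal{T}$ for all~$x$. Choose also a continuous $\eta\colon E^{(k)}\to\R^m$ with $\eta(gx)=\alpha(g)+\eta(x)$. Writing $[u]$ for the result of rounding each coordinate of $u$ toward zero, define
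\[
\theta(x)\;=\;\Bigl(\prod_t z_t\bigl(-[\mu_x(t)\eta(x)]\bigr)\Bigr)\gamma(x)\;\in\;G.
\]
The factors of the product commute. The function $\theta$ is $H$-equivariant, and $\alpha\theta$ is bounded, since $\alpha\gamma-\eta$ is bounded and at most $|\mathcal{T}|$ terms are rounded. Let $c$ be a bound for~$|\alpha\theta|$.

Suppose $y$ is sufficiently close to~$x$. Then the vectors $[\mu_y(t)\eta(y)]$ vanish off the support of~$\mu_x$, and on this support they differ from $[\mu_x(t)\eta(x)]$ by at most $1$ in each coordinate. Also $\gamma(y)Q$ meets $\gamma(x)Q$. Hence
\[
\theta(x)^{-1}\theta(y)\;=\;\Bigl(\prod_{t\in\mathcal{T}}z_t(\varepsilon_t)\Bigr)\gamma(x)^{-1}\gamma(y),\qquad\varepsilon_t\in\{0,\pm1\}^m,
\]
and this lies in a finite set $J\subset G$ that does not depend on $x$ or~$y$.

Let $Y$ be the simplicial complex with vertex set $\{g\in G:|\alpha(g)|\leq c\}$ whose simplices are the sets in which any two elements satisfy $g^{-1}g'\in JJ^{-1}$. Then $H$ acts on $Y$ with finite stabilizers and finitely many orbits of simplices. Take a locally finite partition of unity $\{\rho_i\}$ on $E^{(k)}$ and points~$x_i$, permuted compatibly by~$H$, such that $\theta(x_i)^{-1}\theta(y)\in J$ whenever $\rho_i(y)>0$. Then $y\mapsto\sum_i\rho_i(y)\theta(x_i)$ is an $H$-equivariant map $E^{(k)}\to Y$. By Proposition~\ref{prop:Criterion}, the group $H$ has type~$F_k$.
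\end{proof}

\bigskip
\end{document}
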